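# On the ergodicity of singular skew products without Diophantine conditions and its applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove ergodicity of real extensions of area-preserving surface flows with no Diophantine or symmetry assumption. Take any such flow with a finite non-empty set of fixed points and analytic saddles. On each ergodic component of positive area, almost every smooth observable of zero mean has an ergodic extension. If the saddles are non-degenerate, it suffices that the values of the observable at the saddles lie in an explicit open set of full measure. An example shows that some condition on these values is needed. The proofs rest on a dichotomy, dissipative or ergodic, for singular skew products over every ergodic interval exchange. The method also works over arbitrary ergodic transformations: adding a logarithmic singularity, at almost any position, makes any integrable cocycle of zero mean ergodic.

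## 1. Introduction

Let $T$ be an interval exchange transformation (IET) of $\mathbb T=\mathbb R/\mathbb Z$. Thus $T$ is a right-continuous bijection which is a translation on every arc of $\mathbb T\setminus D$, where $D$ is a finite non-empty set. Every IET of $[0,1)$ has this form. Put $d(x)=\operatorname{dist}(x,D)$. Let $X\subseteq\mathbb T$ be an invariant set of positive Lebesgue measure on which $T$ is ergodic. For a cocycle $\varphi$ we consider the skew product
$$T_\varphi(x,r)=(Tx,r+\varphi(x))\quad\text{on }X\times\mathbb R,$$
and we write $S_n\varphi=\sum_{0\le j<n}\varphi\circ T^j$.

An ergodic skew product is conservative. Our aim is to prove the converse for cocycles with singularities at the points of $D$, with no further assumption on $T$.

We say that $\varphi\in C^\infty(\mathbb T\setminus D)$ has *singularities of order* $b\ge0$ if there are constants $C_a^\pm$, $a\in D$, such that for every $k\ge0$
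$$\frac{d^k}{ds^k}\Big(\varphi''(a\pm s)-C_a^\pm s^{-2-b}\Big)=o(s^{-2-b-k})\quad\text{as }s\to0^+.\tag{1.1}$$
The order $b=0$ corresponds to $\log(1/s)$, and $b>0$ to $s^{-b}$.

A finite family $(c_i)$ of real numbers is *non-resonant* if $\sum n_ic_i\ne0$ for every integer $m\ge0$ and every non-zero vector $(n_i)$ with entries in $\{0,m,m+1\}$. Numbers of the same strict sign are non-resonant, and so are rationally independent numbers. The resonant families form a countable union of hyperplanes. This union is closed, since as $m\to\infty$ the hyperplanes accumulate only on those with $m=0$.

**Theorem 1.1.** *Let $T$ and $X$ be arbitrary. Suppose that $\varphi$ has singularities of order $b\ge0$ and that both $(C^+_a)_{a\in D}$ and $(C^-_a)_{a\in D}$ are non-resonant. Then $T_\varphi$ is either totally dissipative or ergodic. In particular, if $b<1$, it is ergodic if and only if $\int_X\varphi=0$.*

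The next result allows singularities of different strengths at different points.

**Theorem 1.2.** *Let $T$ and $X$ be arbitrary. Let $w:\mathbb T\setminus D\to\mathbb R$ and $A>1$ satisfy*
$$w\ge d^{-2},\qquad A^{-1}\le w(y)/w(x)\le A\quad\text{whenever }|y-x|\le d(x)/2 .$$
*Let $\zeta,\varphi\in C^2(\mathbb T\setminus D)$ satisfy*
$$A^{-1}w-A\le\zeta''\le Aw,\qquad|\varphi''|\le Aw .$$
*Then $T_\zeta$ is either totally dissipative or ergodic. If $\zeta$ and $\varphi$ are integrable with zero mean on $X$, then $T_{\varphi+\lambda\zeta}$ is ergodic for a.e. $\lambda\in\mathbb R$.*

Part of the argument does not use the structure of IETs at all.

**Theorem 1.3.** *Let $T$ be any ergodic automorphism of a standard probability space $(X,\mu)$, and let $\varphi\in L^1(\mu)$ have zero mean.*

(i) *If $\zeta\in L^1(\mu)$ has zero mean and $|S_n\varphi|+|S_n\zeta|\to\infty$ a.e., then $T_{\varphi+\lambda\zeta}$ is ergodic for a.e. $\lambda\in\mathbb R$.*

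(ii) *Let $\xi:X\to\mathbb T$ be uniformly distributed. Let $\theta:\mathbb T\to\mathbb R$ have zero mean and satisfy (1.1) with $D=\{0\}$, $b<1$ and $C_0^\pm\neq0$; for example, $\theta(x)=\log|2\sin\pi x|$. Then the skew product given by $\varphi+\theta(\xi-\beta)$ is ergodic for a.e. $\beta\in\mathbb T$.*

Theorem 1.1 also applies to non-integrable cocycles. Berk and Kotlewski [BK] showed that $-x^{-b}+(1-x)^{-b}$ is dissipative over a.e. symmetric IET when $b>1$. They asked about recurrence and ergodicity for $b=1$. We answer this for rotations.

**Corollary 1.4.** *The cocycle $-\frac1x+\frac1{1-x}$ gives an ergodic skew product over every irrational rotation.*

The main application is to Birkhoff integrals of surface flows, which we describe next.

## 2. Applications to locally Hamiltonian flows

Let $M$ be a compact connected orientable surface with a smooth area form $\omega$, and let $\psi_{\mathbb R}$ be a smooth flow preserving $\omega$. Contracting $\omega$ with the generator of the flow gives a closed $1$-form $\eta$, whose local primitives $H$ are the Hamiltonians. *Throughout, the set of fixed points is finite and non-empty.*

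A *saddle* is a fixed point which is not a local extremum of $H$. It is *analytic* if $H$ is real-analytic in some smooth chart around it. This covers non-degenerate saddles, perfect saddles $H=\Im z^m$, and imperfect ones such as $y^2-x^4$. Arbitrary saddle connections are allowed.

The surface splits into finitely many periodic and minimal components. Each minimal component splits, up to a null set, into finitely many invariant sets of positive area on which the flow is ergodic. We call these sets *ergodic components*.

For $f\in C^\infty(M)$, the *extension* of the flow is
$$\psi^f_t(x,r)=\Big(\psi_tx,\ r+\int_0^tf(\psi_sx)\,ds\Big).$$
Let $E$ be an ergodic component. If $\psi^f_{\mathbb R}$ is ergodic on $E\times\mathbb R$, then $\int_Ef\omega=0$. Moreover, Hopf's ratio theorem then shows that the Birkhoff integrals of $f$ are equidistributed on $\mathbb R$: for a.e. $x\in E$ and all bounded non-degenerate intervals $I,J$,
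$$\lim_{L\to\infty}\frac{|\{t\in[0,L]:\int_0^tf(\psi_sx)\,ds\in I\}|}{|\{t\in[0,L]:\int_0^tf(\psi_sx)\,ds\in J\}|}=\frac{|I|}{|J|}.$$

### 2.1. Historical overview

In genus one, Fayad and Lemańczyk [FL] proved ergodicity for an asymmetric logarithmic singularity and almost every rotation number.

In genus $g\ge2$, Birkhoff integrals have a deviation spectrum whose coefficients are invariant distributions $D_1(f),\dots,D_g(f)$; see [Fo, FU2, FK]. Frączek and Ulcigrai proved ergodicity of extensions for flows of periodic type [FU1]. They then proved it for almost every minimal flow with non-degenerate saddles [FU2], for observables on which all the $D_i$ vanish and which are non-zero at some saddle. Explicit examples were given in [BTU].

Berk, Frączek and Trujillo [BFT] extended these results to perfect saddles, and to hyper-elliptic components with one saddle and with saddle loops. They also constructed anti-symmetric examples with imperfect saddles. Their Conjecture 2.3 predicts ergodicity on all minimal components of typical flows with perfect saddles, when the distributions responsible for polynomial growth vanish and the logarithmic term does not.

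All these results use Diophantine conditions, and much less is known for *every* base. Berk, Trujillo and Wu [BTW] treated the cocycle $x-\frac12$ over every ergodic symmetric IET. In finite measure, Kanigowski, Okunev and Zelada [KOZ] proved weak mixing for every ergodic flow with analytic saddles.

### 2.2. Main results and new ingredients

**Theorem 2.1.** *Let $\psi_{\mathbb R}$ be any flow as above whose saddles are analytic, and let $E$ be any ergodic component. Let $h\in C^\infty(M)$ be positive at every saddle, with $\int_Eh\omega=0$. Then $\psi^h_{\mathbb R}$ is ergodic on $E\times\mathbb R$. Moreover, for every $f\in C^\infty(M)$ with $\int_Ef\omega=0$, the extension $\psi_{\mathbb R}^{f+\lambda h}$ is ergodic on $E\times\mathbb R$ for a.e. $\lambda\in\mathbb R$.*

Such an $h$ always exists: take $h=1-ch_1$, where $h_1\ge0$ vanishes exactly at the fixed points. So for every flow, almost every observable of zero mean has an ergodic extension, in the sense of prevalence [HSY]. The presence of a fixed point is essential. For a Diophantine linear flow on the torus, every smooth function of zero mean is a coboundary.

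For non-degenerate saddles the condition on the observable can be made explicit. Let $\pm\chi_\sigma$, with $\chi_\sigma>0$, be the eigenvalues of the linearized vector field at a saddle $\sigma$.

**Theorem 2.2.** *Let $\psi_{\mathbb R}$ be any flow as above whose saddles are non-degenerate, and let $E$ be any ergodic component. Let $f\in C^\infty(M)$. Suppose that the family of the numbers $f(\sigma)/\chi_\sigma$, with each saddle listed twice, is non-resonant. Then $\psi^f_{\mathbb R}$ is ergodic on $E\times\mathbb R$ if and only if $\int_Ef\omega=0$.*

The hypothesis holds on an open set of full measure of saddle values, and this set does not depend on the frequencies of the flow. With one saddle it reads $f(\sigma)\ne0$. For these observables, Theorem 2.2 gives the conclusion of [BFT, Conjecture 2.3] for every flow, and with no condition on $D_2(f),\dots,D_g(f)$.

For a theorem about every flow, it is not enough that $f$ be non-zero at the saddles.

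**Theorem 2.3.** *For every irrational $\alpha$ there are a flow on the torus and a smooth $f$ with the following properties. The fixed points are non-degenerate, there are four saddles, and all saddle connections are loops. The return map to a closed transversal is the rotation by $\alpha$. The function $f$ equals $\pm1$ at each saddle and has zero mean on the unique ergodic component. The extension $\psi^f_{\mathbb R}$ is not ergodic over this component.*

Thus the resonant cases of the conjecture need an assumption on the flow, and we do not treat them here. Nor do our results contain [BFT, Theorem 1.1], which allows singularities weaker than the logarithm and non-singular endpoints.

The proofs combine recurrence with Lebesgue density. This scheme appears in [CF, CR, ABT, BTW], and the papers [CR, ABT] also perturb the cocycle by moving its discontinuities. In those works one has to find returns of the skew product at times when the base has good geometry. Here any return will do, for two reasons.

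- Every orbit segment of an IET has a rigid structure at the scale of its closest approach to $D$ (Section 3). This rules out cancellations between non-resonant singularities. The usefulness of having a singularity at every discontinuity was observed, for convex roof functions, in [KOZ].
- When singularities of different strengths might cancel, we consider the pair $(\varphi,\zeta)$. If it is recurrent, we vary the point. If it is transient, we vary the parameter $\lambda$, which needs no information on the base (Section 5).

## 3. Spacing of orbit segments

Let $T$ be an IET. Call $x$ *regular* if it is not periodic and its forward orbit avoids $D$. Almost every point of $X$ is regular. For a regular $x$ and $n\ge1$ put
$$x_j=T^jx,\qquad\rho=\rho_n(x)=\min_{0\le j<n}d(x_j).$$
Then
$$T(x_j+v)=x_{j+1}+v\qquad\text{for }|v|<\rho,\ 0\le j<n.\tag{3.1}$$

The following is a relative of the three-gap theorem.

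**Proposition 3.1.** *There are an integer $m\ge1$ and a number $0<\delta\le\rho/2$ such that $\{x_0,\dots,x_{n-1}\}$ is a disjoint union of arithmetic progressions with step $\delta$, each having $m$ or $m+1$ terms. The arcs spanned by these progressions avoid $D$ and are at distance at least $\rho/2$ from each other. Moreover, $\rho_n(x)\to0$ as $n\to\infty$.*

*Proof.* Suppose that $x_{i+q}=x_i+v$, where $0\le i<i+q<n$ and $|v|<\rho$. Then $v\neq0$. By (3.1) and the injectivity of $T$, this relation passes from $i$ to $i\pm1$. Hence
$$x_{j+q}=x_j+v\qquad\text{for all }0\le j<n-q.\tag{3.2}$$
Call $q$ a *close return* if $|v|<\rho/2$, and write $v=v_q$.

We claim that all the $v_q$ have the same sign. Otherwise there are close returns $q<q'$ with, say, $v_q>0>v_{q'}$; the other case is symmetric. Since $x_{q'}=x_q+(v_{q'}-v_q)$, relation (3.2) holds for $q'-q$ with a displacement in $(-\rho,0)$.

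If $j<n-q$, then $x_{j+q}$ lies to the right of $x_j$ at distance less than $\rho$. If $n-q\le j<n$, then $j\ge q'-q$, and the same is true of $x_{j-(q'-q)}$. So every point of the segment has a right neighbour closer than $\rho$. This fails for the last point of the segment before a point of $D$, and the claim follows.

Let $q$ be the least close return. If $q'>q$ is another one, then $|v_{q'}-v_q|<\rho/2$ by the claim, so $q'-q$ is a close return. By induction, every close return is a multiple of $q$.

Take the progressions $\{x_j:j\equiv i\bmod q\}$, with $m=\lfloor n/q\rfloor$ and $\delta=|v_q|$. Points of different progressions are at least $\rho/2$ apart. Since $\delta<\rho/2$, the same holds for the arcs they span, and these arcs avoid $D$. If there is no close return, take singletons, with $m=1$ and $\delta=\rho/2$.

Finally, suppose that $\rho_n(x)\ge\rho_*>0$ for all $n$. Two points of the orbit are at distance less than $\rho_*$. So (3.2) holds for some $q$, some $0<|v|<\rho_*$ and all $j$. Then $x_{kq}=x+kv$ enters the $\rho_*$-neighbourhood of $D$, a contradiction. ∎

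Put $K=\min(m,\rho/\delta)\ge1$. An arc of length $\rho$ meets at most three progressions, and contains at most $K+1$ points of each. Hence
$$\text{every arc of length }\rho\text{ contains at most }6K\text{ of the points }x_0,\dots,x_{n-1}.\tag{3.3}$$
In particular $n\le12K/\rho$. The progression that comes closest to $D$ has at least $K$ points within $2\rho$ of $D$. Therefore
$$\rho^2\sum_{j<n}d(x_j)^{-2}\ge\frac K4\ge\frac{n\rho}{48}.\tag{3.4}$$

## 4. Ergodicity criterion and rescaling argument

We use two standard facts; see [Sch1, Aa, At]. A cocycle with values in $\mathbb R^k$ over an ergodic automorphism is either *recurrent* or *transient*. In the first case $\liminf|S_n\Phi|=0$ a.e. and the skew product is conservative. In the second case $|S_n\Phi|\to\infty$ a.e. and the skew product is totally dissipative. An integrable real cocycle is recurrent if and only if its mean is zero.

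Let $L$ be the circle or a bounded open interval, and let $Y$ be a standard probability space. Let $R$ be a measure-preserving automorphism of $Z=L\times Y$, not necessarily ergodic, and let $\Phi:Z\to\mathbb R^k$ be measurable. For $z=(s,y)$ write $z+v=(s+v,y)$.

We call $n_i\to\infty$ a *return sequence* at $z$ if $S_{n_i}\Phi(z)\to0$. We call it *shearing* at $z$ if there are positive numbers $\varrho_i\to0$ such that:

- **(S1)** $R^{n_i}(z+v)=R^{n_i}z+v$ for $|v|\le\varrho_i$;
- **(S2)** the functions $u\mapsto S_{n_i}\Phi(z+\varrho_iu)-S_{n_i}\Phi(z)$ converge uniformly on $[-1,1]$ to a non-constant continuous function.

A *period* of a bounded measurable function on $\mathbb R^k$ is a translation that preserves it almost everywhere. The periods form a closed subgroup of $\mathbb R^k$.

**Theorem 4.1 (Ergodicity criterion).** *Let $Z_0\subseteq Z$ be an invariant set such that $R_\Phi$ is conservative on $Z_0\times\mathbb R^k$. Suppose that at a.e. $z\in Z_0$ every return sequence has a shearing subsequence. Let $F:Z_0\times\mathbb R^k\to\mathbb R^l$ be bounded, measurable and $R_\Phi$-invariant. Then, for a.e. $z\in Z_0$, the group of periods of $F(z,\cdot)$ is not discrete. In particular, if $k=1$, then $F$ does not depend on the fibre coordinate.*

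*Proof.* Put $F=0$ over $Z\setminus Z_0$. Let $G(z)$ be the convolution of $F(z,\cdot)$ with a Gaussian density. This convolution is injective on $L^\infty$, so $G(z)$ and $F(z,\cdot)$ have the same periods.

The functions $G(z)$ are uniformly bounded and uniformly Lipschitz. So $G$ is a measurable map into a compact metric space $(\mathcal K,\operatorname{dist})$ of functions, with the topology of locally uniform convergence. The translations $\vartheta_v$, $v\in\mathbb R^k$, act continuously on $\mathcal K$, and invariance of $F$ gives
$$G(R^nz)=\vartheta_{S_n\Phi(z)}G(z)\qquad\text{for a.e. }z\text{ and all }n.\tag{4.1}$$
By Fubini's theorem, for a.e. $z$ this also holds at $z+v$ for a.e. admissible $v$.

The Lebesgue differentiation theorem on the lines $L\times\{y\}$ gives
$$\lim_{\varrho\to0}\int_{-1}^1\operatorname{dist}\big(G(z+\varrho u),G(z)\big)\,du=0\qquad\text{for a.e. }z.\tag{4.2}$$
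By Egorov's theorem, $Z_0$ is covered, up to a null set, by countably many sets $B\subseteq Z_0$ on which (4.2) is uniform. Fix such a $B$.

Apply conservativity to the sets $B\times\{|r|<\varepsilon\}$. For a.e. $z\in B$ we obtain a return sequence with $R^{n_i}z\in B$. Passing to a subsequence, we may assume that it is shearing. Let $\gamma$ be the limit in (S2), and put $z_i(u)=z+\varrho_iu$.

By (4.1), $G(R^{n_i}z)\to G(z)$. Now use the uniformity of (4.2) at $z$ and at the points $R^{n_i}z$, together with (S1). Along a further subsequence,
$$G(z_i(u))\to G(z)\quad\text{and}\quad G(R^{n_i}z_i(u))\to G(z)\qquad\text{for a.e. }u\in[-1,1].$$
Also $S_{n_i}\Phi(z_i(u))\to\gamma(u)$. Passing to the limit in (4.1) at the points $z_i(u)$ gives
$$\vartheta_{\gamma(u)}G(z)=G(z)$$
for a.e. $u$, and hence for all $u$. So the group of periods contains a non-constant continuous curve. ∎

The next lemma produces the limit required in (S2).

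**Lemma 4.2.** *Let $j\ge1$, $C\ge2$ and $N_i\ge1$. Let $g_i:[-1/C,1/C]\to\mathbb R^k$ be $C^j$-maps. Suppose that $|g_i^{(j)}|\le CN_i$, and that the first coordinate of $g_i^{(j)}$ has modulus at least $N_i/C$ everywhere. Then there are $0<\ell_i\le1/C$ such that a subsequence of*
$$\tilde g_i(u)=g_i(\ell_iu)-g_i(0)$$
*converges uniformly on $[-1,1]$ to a non-constant continuous function.*

*Proof.* Define $\ell_i$ by
$$N_i\ell_i^j+\sum_{1\le l<j}|g_i^{(l)}(0)|\,\ell_i^l=C^{-j}.$$
Then $\ell_i\le1/C$, and the $\tilde g_i$ are bounded in $C^j([-1,1])$. So a subsequence converges in $C^{j-1}$.

Suppose that the limit is constant. Then the sum over $l$ tends to $0$, so $N_i\ell_i^j\to C^{-j}$. But the first coordinate of $\tilde g_i^{(j-1)}(1)-\tilde g_i^{(j-1)}(0)$ has modulus at least $N_i\ell_i^j/C$, while it should tend to $0$. This is a contradiction. ∎

## 5. Skew products over arbitrary ergodic transformations

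In this section $T$ is any ergodic automorphism of $(X,\mu)$. Given a measurable family $(\varphi_s)_{s\in L}$ of real cocycles, we apply the criterion to
$$Z=L\times X,\qquad R=\mathrm{id}\times T,\qquad\Phi(s,x)=\varphi_s(x).$$
Condition (S1) is then automatic.

**Proposition 5.1.** *Suppose that every $\varphi_s$ is recurrent, and that at a.e. $(s,x)$ every return sequence has a shearing subsequence. Then $T_{\varphi_s}$ is ergodic for a.e. $s$.*

*Proof.* The map $R_\Phi$ is conservative, because the sections of a wandering set are wandering. Fix a positive probability density $p$ on $X\times\mathbb R$. Fix also a countable family of bounded functions $v$ that is dense in $L^1(p\,d\mu\,dr)$. Put
$$F_v(s,\cdot)=\lim_{n\to\infty}\frac{\sum_{j<n}(vp)\circ T_{\varphi_s}^j}{\sum_{j<n}p\circ T_{\varphi_s}^j}.$$
By Hopf's theorem, $F_v(s,\cdot)$ is the conditional expectation of $v$ on the invariant $\sigma$-algebra of $T_{\varphi_s}$, with respect to $p\,d\mu\,dr$.

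The function $F_v$ is jointly measurable, bounded and $R_\Phi$-invariant. By Theorem 4.1 it does not depend on $r$. So, for a.e. $s$, every $F_v(s,\cdot)$ is a $T$-invariant function of $x$, and is therefore constant. For these $s$ the invariant $\sigma$-algebra is trivial. ∎

*Proof of Theorem 1.3.* In both parts all cocycles of the family are integrable with zero mean, hence recurrent.

(i) Let $\lambda$ range over a bounded interval, and let $(n_i)$ be a return sequence at $(\lambda,x)$. For a.e. $x$ we have
$$S_{n_i}\varphi(x)+\lambda S_{n_i}\zeta(x)\to0,\qquad|S_{n_i}\varphi(x)|+|S_{n_i}\zeta(x)|\to\infty .$$
Hence $|S_{n_i}\zeta(x)|\to\infty$. With $\varrho_i=1/|S_{n_i}\zeta(x)|$, the function in (S2) is $u\mapsto\pm u$. So a subsequence is shearing, and Proposition 5.1 applies.

(ii) Put $j=2$ if $C_0^+C_0^->0$, and $j=1$ otherwise. Integrating (1.1) gives
$$\theta'(\pm s)\sim\mp\frac{C_0^\pm}{1+b}\,s^{-1-b}.$$
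So in both cases $\theta^{(j)}$ has the same sign on the two sides of $0$. Write $\|y\|=\operatorname{dist}(y,0)$. For a suitable sign and some $A>1$,
$$A^{-1}\|y\|^{-j-b}-A\le\pm\theta^{(j)}(y)\le A\|y\|^{-j-b}.$$

Fix $(\beta,x)$ and put
$$y_l=\xi(T^lx)-\beta,\qquad\rho=\min_{l<n}\|y_l\|,\qquad N=\rho^j\sum_{l<n}\|y_l\|^{-j-b}\ge1 .$$
For a.e. $(\beta,x)$ we have $\rho>0$ for all $n$, and $\rho\to0$. Since $\|y\|^{-j-b}$ is not integrable, the ergodic theorem also gives $n\rho^j=o(N)$.

The Birkhoff sum at the parameter $\beta+\rho u$ is
$$g(u)=S_n\varphi(x)+\sum_{l<n}\theta(y_l-\rho u).$$
For $|u|\le1/2$ we have $\frac12\|y_l\|\le\|y_l-\rho u\|\le\frac32\|y_l\|$. Hence $N/C\le|g^{(j)}(u)|\le CN$ for all large $n$, with $C$ independent of $n$. By Lemma 4.2, every sequence $n_i\to\infty$ has a shearing subsequence. Proposition 5.1 applies again. ∎

## 6. Singular skew products over IETs

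We now apply Theorem 4.1 with $Z=\mathbb T$, $R=T$ and $Z_0=X$. At a regular point, (S1) holds for every $\varrho_i<\rho_{n_i}(x)$, by (3.1). If a real cocycle is recurrent and satisfies the hypothesis of Theorem 4.1, then every bounded invariant function depends only on $x$. Such a function is constant, so the skew product is ergodic.

*Proof of Theorem 1.2.* Let $x$ be regular, and put
$$g(u)=(g_1,g_2)(u)=(S_n\zeta,S_n\varphi)(x+\rho u),\qquad N=\rho^2\sum_{j<n}w(x_j)\ge1 .$$
By (3.4), $n\rho^2\le48\rho N$. So for $|u|\le1/2$,
$$g_1''(u)\ge A^{-2}N-An\rho^2\ge(A^{-2}-48A\rho)N,\qquad|g''(u)|\le2A^2N .$$
Recall that $\rho\to0$. By Lemma 4.2, every sequence $n_i\to\infty$ has a subsequence that is shearing at $x$. This holds both for $\zeta$ and for the pair $\Phi=(\zeta,\varphi)$. The first assertion follows.

Now assume that both means are zero. If $\Phi$ is transient, Theorem 1.3(i) gives the second assertion.

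Suppose that $\Phi$ is recurrent. We show that at most one value of $\lambda$ is exceptional. Otherwise there are $\lambda_1\ne\lambda_2$ and non-constant bounded functions $F_1,F_2$, invariant under $T_{\varphi+\lambda_1\zeta}$ and $T_{\varphi+\lambda_2\zeta}$ respectively. By the ergodicity of $T$, for a.e. $x$ neither $F_i(x,\cdot)$ is constant. So their groups of periods $\Lambda_i(x)\subset\mathbb R$ are discrete. The map
$$F(x,r_1,r_2)=\big(F_1(x,\lambda_1r_1+r_2),\ F_2(x,\lambda_2r_1+r_2)\big)$$
is $T_\Phi$-invariant. The group of periods of $F(x,\cdot)$ is
$$\{v\in\mathbb R^2:\lambda_iv_1+v_2\in\Lambda_i(x)\text{ for }i=1,2\},$$
which is discrete. This contradicts Theorem 4.1. ∎

*Proof of Theorem 1.1.* Fix a regular point $x$ and a sequence $n_i\to\infty$. It suffices to find a shearing subsequence. We use the notation of Section 3 for $n=n_i$. We usually omit the index $i$, and we pass to subsequences freely. Put
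$$g(u)=S_n\varphi(x+\rho u),\qquad N=K\rho^{-b}\ge1 .$$

**Step 1. The limit of $g''/N$.** For $a\in D$, consider the points $x_j$, $j<n$, in the arc of $\mathbb T\setminus D$ that begins at $a$. Let $\nu^+_{a,i}$ give mass $1/K$ to each of the numbers $(x_j-a)/\rho$. Define $\nu^-_{a,i}$ in the same way from the numbers $(a-x_j)/\rho$ and the arc that ends at $a$.

These measures are supported in $[1,\infty)$. By (3.3), they give mass at most $6$ to each unit interval. So we may assume that they converge vaguely to measures $\nu_a^\pm$. Put
$$\nu^\pm=\sum_{a\in D}C_a^\pm\nu_a^\pm,\qquad P^\pm(z)=\int(p\pm z)^{-2-b}\,d\nu^\pm(p),\qquad P=P^++P^- .$$
We claim that
$$g''/N\to P\quad\text{uniformly on }[-\tfrac12,\tfrac12],\text{ with all derivatives}.\tag{6.1}$$

On each arc $(a,a')$ of $\mathbb T\setminus D$, write
$$\varphi''(y)=C_a^+(y-a)^{-2-b}+C_{a'}^-(a'-y)^{-2-b}+e(y).$$
The first two terms contribute to $g''(u)/N$ exactly
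$$\sum_{a\in D}\Big(C_a^+\int(p+u)^{-2-b}\,d\nu^+_{a,i}(p)+C_a^-\int(p-u)^{-2-b}\,d\nu^-_{a,i}(p)\Big).$$
This converges to $P$ with all derivatives, by vague convergence and the uniform bound on masses.

To estimate the last term, put
$$\varepsilon_k(s)=\sup_{0<d(y)\le s}d(y)^{2+b+k}|e^{(k)}(y)| .$$
By (1.1), $\varepsilon_k$ is bounded and tends to $0$ as $s\to0$. For each integer $p\ge1$, at most $12K\,\#D$ of the points satisfy $p\rho\le d(x_j)<(p+1)\rho$. For these points $p\rho/2\le d(x_j+\rho u)\le3p\rho$. So $e$ contributes to $g^{(k+2)}/N$ at most a constant times
$$\sum_{p\ge1}\varepsilon_k(3p\rho)\,p^{-2},$$
which tends to $0$. This proves (6.1).

**Step 2. One of $\nu^+,\nu^-$ is non-zero.** By symmetry, assume that for all $i$ the closest approach to $D$ occurs on the right of a point of $D$. Let $p_{a,i}=\min\operatorname{supp}\nu^+_{a,i}$, with the value $\infty$ for the zero measure. We may assume that $p_{a,i}\to p_a\in[1,\infty]$. The set $S=\{a:p_a=1\}$ is non-empty.

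Choose $0<c<1/2$ with $p_a>1+c$ for all $a\notin S$. By Proposition 3.1, only the first progression to the right of each $a\in S$ contributes to $\nu^+$ on $[1,1+c)$. After rescaling, this progression is
$$\{p_{a,i}+l\delta/\rho:0\le l<m_a\},\qquad m_a\in\{m,m+1\}.$$
Along a subsequence, one of three cases occurs.

- *$\delta/\rho$ has a positive limit.* Then $K$ tends to a finite $K_\infty$, and $\nu^+(\{1\})=K_\infty^{-1}\sum_{a\in S}C_a^+$.
- *$\delta/\rho\to0$, and $m$ and all the $m_a$ are constant.* Then $K=m$ eventually, and $\nu^+(\{1\})=m^{-1}\sum_{a\in S}m_aC_a^+$.
- *$\delta/\rho\to0$ and $m\to\infty$.* Then $K\to\infty$. Each of the progressions differs from $\{1+l\delta/\rho:0\le l<m\}$ by a translation tending to $0$ and by at most one point. So the measures $\nu_a^+$, $a\in S$, have a common restriction $\nu_*$ to $[1,1+c)$. At least $cK/2$ points of this last set lie in $[1,1+c/2]$, so $\nu_*\ne0$. On $[1,1+c)$ we have $\nu^+=\big(\sum_{a\in S}C_a^+\big)\nu_*$.

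In each case non-resonance gives $\nu^+\ne0$.

**Step 3. $P$ does not vanish identically.** The function $P^+$ is holomorphic in $\{\Re z>-1\}$ and bounded in $\{\Re z\ge0\}$. The function $P^-$ is holomorphic in $\{\Re z<1\}$ and bounded in $\{\Re z\le0\}$.

Suppose that $P\equiv0$ near $0$. Then $P^+$ and $-P^-$ glue to a bounded entire function, which tends to $0$ at $+\infty$. Hence $P^+\equiv0$. For $z>0$,
$$\Gamma(2+b)\,P^+(z)=\int_0^\infty e^{-zv}\,v^{1+b}\Big(\int e^{-pv}\,d\nu^+(p)\Big)\,dv .$$
Uniqueness of the Laplace transform, used twice, gives $\nu^+=0$. In the same way $\nu^-=0$. This contradicts Step 2.

**Step 4. Conclusion.** Since $P$ is analytic, $P^{(j-2)}(0)\ne0$ for some $j\ge2$. By (6.1), there is $C\ge2$ such that, for large $i$,
$$N/C\le|g^{(j)}|\le CN\quad\text{on }[-1/C,1/C].$$
Lemma 4.2 gives a shearing subsequence, and Theorem 4.1 gives the dichotomy. If $b<1$, then $\varphi$ is integrable, so it is recurrent exactly when its mean is zero. ∎

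*Proof of Corollary 1.4.* The cocycle $\varphi$ satisfies (1.1) with $D=\{0\}$, $b=1$ and $C_0^\pm=\mp2$. By Theorem 1.1 it suffices to prove recurrence.

We use a theorem of Schmidt [Sch2]: a transient real cocycle over an ergodic automorphism of $(X,\mu)$ satisfies
$$\liminf_{\varepsilon\to0}\ \liminf_{n\to\infty}\ \frac1{\varepsilon n}\sum_{l\le n}\mu\big(|S_l\varphi|\le\varepsilon l\big)=0.\tag{6.2}$$

The function
$$Q_n(z)=-\frac1n\sum_{j<n}\cot\pi(z+j\alpha)$$
is $1$-periodic, maps the upper half-plane to itself, and tends to $i$ as $\Im z\to\infty$. The mean value property gives $\int_0^1e^{itQ_n(x)}dx=e^{-t}$ for $t>0$. So $Q_n$ has the standard Cauchy distribution.

The function $\varphi(x)+\pi\cot\pi x$ is bounded and has zero mean. Hence $S_n\varphi/n$ converges in distribution to a Cauchy law. Its density is positive at $0$, so (6.2) fails and $\varphi$ is recurrent. ∎

## 7. Applications to flows with analytic saddles

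We first recall the reduction to an IET. See [KH, Chapter 14], and [KOZ, Sections 3 and 4] for a treatment that includes saddle connections.

Let $E$ be an ergodic component. The interior of the minimal component containing $E$ contains a closed transversal. Parametrize it by $\eta$, and rescale $\omega$ so that it is identified with $\mathbb T$.

Let $D\subset\mathbb T$ be the set of points whose forward orbit tends to a saddle without returning to the transversal. It is finite, since analytic saddles have finitely many separatrices. It is non-empty, since otherwise $M$ would be a torus without fixed points. The return map is a translation on each arc of $\mathbb T\setminus D$, so it defines an IET $T$. This IET is ergodic on the trace $X$ of $E$.

Let $\tau$ be the return time, and put
$$\varphi_f(x)=\int_0^{\tau(x)}f(\psi_tx)\,dt .$$
Then $\varphi_f$ is integrable and $\int_X\varphi_f=\int_Ef\omega$. The extension $\psi^f_{\mathbb R}$ is ergodic on $E\times\mathbb R$ if and only if $T_{\varphi_f}$ is ergodic on $X\times\mathbb R$.

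A *sector* of a saddle $\sigma$ is a component of $\{H\ne H(\sigma)\}$ in a small disc around $\sigma$. Let $a\in D$. As $s\to0^+$, the orbit of $a\pm s$ up to its first return follows a finite chain of separatrices. It crosses a non-empty set $\mathcal U_a^\pm$ of sectors, at the levels $H=H(\sigma)\pm s$.

Each of these sectors is crossed once, since otherwise the orbit would close up before returning. For a fixed sign, the sets $\mathcal U_a^\pm$, $a\in D$, are pairwise disjoint, since the orbit segments of different points are disjoint. Finally, $\tau(a\pm s)\to\infty$, while the time spent outside any fixed neighbourhood of the saddles stays bounded.

The next lemma is a version for one sector of the classical expansion of fibre integrals [AGV, Chapter 7]. Resolution of singularities is used for the same purpose in [KOZ].

**Lemma 7.1.** *For $f\in C^\infty(M)$, $a\in D$ and either sign, there is an asymptotic expansion*
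$$\varphi_f(a\pm s)\sim\sum_\kappa s^\kappa\big(c_\kappa+c_\kappa'\log(1/s)\big)\qquad(s\to0^+),$$
*where $\kappa$ runs over a sequence in $(-1,\infty)$ increasing to infinity. The expansion may be differentiated term by term any number of times.*

*Proof.* The part of the orbit away from the saddles contributes a function that is smooth up to $s=0$. So we may assume that $f$ is supported in a small disc around one saddle, with $H(\sigma)=0$. It suffices to consider, for one sector $U$,
$$I(s)=\int_{U\cap\{|H|=s\}}f\,dt .$$
Its Mellin transform is
$$\int_0^\infty s^zI(s)\,ds=\int_U|H|^zf\,\omega .$$

We use Hironaka's theorem in the form stated in [Ati]. There is a proper real-analytic map $\pi$, which is an isomorphism over $\{H\neq0\}$, such that $H\circ\pi=\pm x^py^q$ in local coordinates around each point of $\{H\circ\pi=0\}$. Here we may take $p\ge1$ and $q\ge0$.

In such a chart, $\pi^{-1}U$ is a union of open quadrants, and the Jacobian of $\pi$ has constant sign on each of them. Take a partition of unity, and discard the terms that contribute nothing to $I(s)$ for small $s$. The Mellin transform becomes a finite sum of integrals
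$$\int_{x,y>0}(x^py^q)^z\,W(x,y)\,dx\,dy,\qquad W\in C_c^\infty(\mathbb R^2).$$

Repeated integration by parts continues each of them meromorphically to $\mathbb C$. The poles have order at most two and lie among the points $-l/p$ and, if $q\geq1$, $-l/q$, where $l\ge1$ is an integer. The continuation decays faster than any power of $|\Im z|$ in vertical strips. Shifting the contour to the left in the Mellin inversion formula gives the expansion. The rapid decay allows differentiation of the remainder. ∎

*Proof of Theorem 2.1.* Fix $a\in D$ and a sign, and regard all functions as functions of $s$. Since $\tau=\varphi_1$ tends to infinity, the leading term of its expansion is $c\,s^{-b}\log^e(1/s)$. Here $c>0$, $b\ge0$, $e\in\{0,1\}$ and $(b,e)\ne(0,0)$. By Lemma 7.1, $\tau''\sim c'w$ for some $c'>0$, where
$$w(s)=\begin{cases}s^{-2-b}\log^e(1/s)&\text{if }b>0,\\ s^{-2}&\text{if }b=0.\end{cases}$$

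For every smooth $f$ we have $|\varphi_f|\le\|f\|_\infty\tau$. So the expansion of $\varphi_f$ has no term of larger order than the leading term of $\tau$. Hence the limit $\kappa_f=\lim\varphi_f/\tau$ exists, and
$$\varphi_f''=(\kappa_f+o(1))\,\tau'' .$$
The function $h$ is bounded below by a positive constant near the saddles, and the time spent elsewhere is bounded. Therefore $\kappa_h>0$.

These formulas define $w$ on both sides of every point of $D$. Extend it to a positive continuous function on $\mathbb T\setminus D$, and multiply it by a constant so that $w\ge d^{-2}$. For $A$ large, the hypotheses of Theorem 1.2 hold with $\zeta=\varphi_h$ and $\varphi=\varphi_f$. Both cocycles have zero mean on $X$, and $\varphi_{f+\lambda h}=\varphi_f+\lambda\varphi_h$. The theorem follows. ∎

*Proof of Theorem 2.2.* By the Morse lemma, near a saddle we may take $H=xy$ and $\omega=V\,dx\wedge dy$ with $V>0$. Then $\chi_\sigma=1/V(0,0)$. The integral of $f$ along the orbit at level $s$ in the sector $\{x,y>0\}$ is, up to a bounded term,
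$$\int_{s/\varepsilon}^{\varepsilon}(fV)(x,s/x)\,\frac{dx}x=\frac{f(\sigma)}{\chi_\sigma}\log\frac1s+O(1),$$
where $\varepsilon>0$ is small and fixed. The other three sectors give the same result.

By Lemma 7.1, $\varphi_f$ therefore satisfies (1.1) with $b=0$ and
$$C_a^\pm=\sum_{U\in\mathcal U_a^\pm}\frac{f(\sigma_U)}{\chi_{\sigma_U}},$$
where $\sigma_U$ is the saddle of the sector $U$.

Every saddle has two sectors with $H>H(\sigma)$ and two with $H<H(\sigma)$. So, for either sign, the numbers $C_a^\pm$ are sums over disjoint non-empty subfamilies of the family in Theorem 2.2. A resonance among them would be a resonance of that family. Hence Theorem 1.1 applies. ∎

## Appendix A. Flows with resonant saddles

We prove Theorem 2.3. The coboundary below adapts a construction known for step functions; see [Co, CM].

**Step 1. The flow.** On the annulus $\mathbb T\times[0,1]$ consider the flow of a closed form $dx+dB$, where $B$ is supported in a small disc. Choose $B$ so that the flow has one non-degenerate centre and one non-degenerate saddle, with a loop around the centre. With one exception, the orbit entering at $(x,0)$ leaves at $(x,1)$.

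Let $f_0$ be a smooth function supported in the disc and equal to $1$ at the saddle. Let $\theta(x)$ be its integral along the orbit of $(x,0)$. Then $\theta\in L^1(\mathbb T)$. Write $\theta_v=\theta(\cdot+v)$.

Stack four copies of the annulus, shifted horizontally by $0$, $-\beta$, $-\gamma$ and $-\beta-\gamma$. Glue the top to the bottom by the rotation $T$ through $\alpha$. Let $f$ be the shifted copy of $f_0$ on the first and fourth annuli, and of $-f_0$ on the other two. Then
$$\varphi_f=\theta-\theta_\beta-\theta_\gamma+\theta_{\beta+\gamma},$$
which has zero mean. The only saddle connections are the four loops, provided that
$$\beta,\ \gamma,\ \beta+\gamma,\ \beta-\gamma\notin\mathbb Z\alpha\quad\text{in }\mathbb T.\tag{A.1}$$

**Step 2. The choice of $\beta$ and $\gamma$.** For positive integers $p,q$ put
$$u_{p,q}=S_{p+q}\theta-S_p\theta-S_q\theta=S_q(\theta_{p\alpha}-\theta)=S_p(\theta_{q\alpha}-\theta).$$
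Then
$$u_{p,q}\circ T-u_{p,q}=\theta-\theta_{p\alpha}-\theta_{q\alpha}+\theta_{(p+q)\alpha}.\tag{A.2}$$
Moreover,
$$\|u_{p',q}-u_{p,q}\|_1\le q\,\|\theta_{p'\alpha}-\theta_{p\alpha}\|_1 .$$
For fixed $p$ and $q$, this is arbitrarily small when $p'\alpha$ is close enough to $p\alpha$. The same holds with the roles of $p$ and $q$ exchanged.

The pairs $(\beta,\gamma)$ that violate (A.1) form countably many closed curves in $\mathbb T^2$. We construct $(p_n,q_n)$ inductively, changing first $p$ and then $q$. At step $n$ we move $(p_n\alpha,q_n\alpha)$ off the $n$-th curve. We make the move so small that this point and $u_{p_n,q_n}$ each change by less than $2^{-n}$. We also keep all later moves small enough for the limit to stay off that curve.

Then $(p_n\alpha,q_n\alpha)$ converges to a pair $(\beta,\gamma)$ satisfying (A.1), and $u_{p_n,q_n}$ converges in $L^1$ to a function $u$. Passing to the limit in (A.2) gives
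$$\varphi_f=u\circ T-u .$$
So $r-u(x)$ is a non-constant invariant function of $T_{\varphi_f}$, and $\psi^f_{\mathbb R}$ is not ergodic. ∎
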